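\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\Rd}{\mathbb{R}^d}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\pcf}{\overrightarrow{p_c}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[Competing growths: front and wake]{Competing growths: no coexistence at the front, coexistence in the wake}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garet and Marchand conjectured that two infections on $\Zd$ driven by Bernoulli percolations with parameters $p<\min\{q,\pcf\}$ cannot both grow for ever. We prove this for $d=2$, with no exceptional parameter. We disprove it for large $d$, where the stronger infection can survive on the sites that the weaker one leaves behind. In every dimension, we show that coexistence forces the stronger infection to travel almost entirely on these sites. The same proof settles the conjecture of H\"aggstr\"om and Pemantle on the two-type Richardson model in every dimension. The main step is that the asymptotic shape has no corners.
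\end{abstract}

\maketitle

\section{Introduction}

A \emph{yellow} and a \emph{blue} infection start from two distinct sites $s_1,s_2$ of $\Zd$, $d\ge2$, and compete for the empty sites. An infected site never changes color. In the \emph{Bernoulli model} of Garet and Marchand~\cite{GM06}, time is discrete and a newly infected site makes one attempt on each empty neighbor. The attempts succeed independently, with probability $p$ for yellow and $q$ for blue. In the \emph{Richardson model} of H\"aggstr\"om and Pemantle~\cite{HP98}, time is continuous and an infected site contaminates each empty neighbor at rate $\lambda_1$ for yellow and $\lambda_2$ for blue.

An infection \emph{survives} if it reaches infinitely many sites, and \emph{coexistence} means that both survive. Let $p_c$ and $\pcf$ be the critical parameters of unoriented and oriented bond percolation on $\Zd$.

\begin{conjecture}[\cite{GM06,HP98}]\label{conj}
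Coexistence has probability zero in the Bernoulli model if $p<\min\{q,\pcf\}$, and in the Richardson model if $\lambda_1<\lambda_2$.
\end{conjecture}

Let us review what is known. Two supercritical infections of equal strength can coexist~\cite{HP98,GM05,Hof}. For unequal strengths, H\"aggstr\"om and Pemantle~\cite{HP00} excluded coexistence in the Richardson model for all but countably many ratios $\lambda_2/\lambda_1$. The main theorem of~\cite{GM06} makes the analogous assertion for the Bernoulli model: given $q$, at most countably many $p<\min\{q,\pcf\}$ allow coexistence. It was later shown that two first-passage growths with different speeds cannot both have positive density~\cite{GM08}, and the Richardson model was settled in a half-plane, with sources on the boundary~\cite{ADH}.

Very recently, Amir, Elboim and Kozma~\cite{AEK} proved the conjecture for the Richardson model on $\Z^2$, and announced an extension to other weights. They use planarity, a Mermin--Wagner argument and the strict convexity of the planar asymptotic shape~\cite{OAI}. They leave $d\ge3$ as their main open problem.

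Let $C_p^\infty$ be the infinite cluster of the percolation that drives the yellow infection, in the coupling of Section~\ref{Smodel}. A \emph{blue chain} is a sequence of sites $x_0=s_2,x_1,\dots$, each of which receives the blue infection from the previous one.

\begin{theorem}\label{Tber}
Consider the Bernoulli model with $p_c<p<\min\{q,\pcf\}$.
\begin{itemize}
\item[(i)] Almost surely on the event that yellow survives, every infinite blue chain satisfies $\frac1n\#\{i\le n:\ x_i\in C^\infty_p\}\to0$.
\item[(ii)] If $d=2$, coexistence has probability zero.
\item[(iii)] For every $d$ there is $q_0(p)>p$ such that coexistence has probability zero for all $q\in(p,q_0(p))$.
\end{itemize}
\end{theorem}

In the plane yellow dies out for $p\le p_c$, so (ii) proves the conjecture of Garet and Marchand there. In high dimension, some restriction on $q$ is necessary. Call \emph{wake} the graph formed by the $q$-open edges with no endpoint in $C_p^\infty$. Let $\zeta(a)$ be the extinction probability of a Galton--Watson process with Poisson offspring of mean $a$.

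\begin{theorem}\label{Twake}
Let $1<a<2$.
\begin{itemize}
\item[(i)] If $b\zeta(a)>1$ and $d$ is large, the wake almost surely has an infinite component whenever $2dp\le a$ and $2dq\ge b$.
\item[(ii)] There is $b>1/\zeta(a)$ such that the following holds for large $d$. If $2dp\ge a$, $2dq\le b$ and $p<\min\{q,\pcf\}$, then coexistence has positive probability for some pair of sources if and only if the wake has an infinite component.
\end{itemize}
Consequently, for every large $d$, the Bernoulli part of Conjecture~\ref{conj} fails on a nonempty open set of pairs $(p,q)$.
\end{theorem}

In particular, Theorem~1.2 of~\cite{GM06} does not hold as stated for large $d$. Its proof (Section~6, Step~1) considers that blue is blocked once yellow holds all the sites of its own infinite cluster in an annulus. This overlooks the wake. The threshold $b\zeta(a)=1$ is the one found by M.~Newman~\cite{MN} for two successive epidemics on a random graph. Percolation of the complement of $C_p^\infty$ is studied in~\cite{GHK,BDNS}. We do not decide whether the Bernoulli conjecture holds for all $q$ in the small dimensions $d\ge3$.

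The Richardson model leaves no wake, and there the answer is complete.

\begin{theorem}\label{Tric}
In the Richardson model on $\Zd$, for every $d\ge2$ and all $\lambda_1\neq\lambda_2$, coexistence has probability zero.
\end{theorem}

The difficulty is that blue might remain for ever at the bottom of a valley of the yellow front, with no room to use its speed. We show that the front is flat near most sites of \emph{any} path. This requires some regularity of the asymptotic shape.

Sections~\ref{Smodel} and~\ref{Sprimer} describe the models and collect the estimates on passage times. The next two sections concern a single first-passage percolation, with exponential weights or with the chemical distance of parameter $p\in(p_c,\pcf)$.

A \emph{$K$-bypass} of a geodesic $\gamma$ is a path that meets $\gamma$ only at its two ends, and whose time exceeds by at most $K$ that of the part of $\gamma$ which it skips. Its \emph{span} is the number of skipped edges. Put $\psi(\ell)=\exp(-\sqrt{\log\log\ell}\,)$. The first key result is proved in Section~\ref{Sbypass}.

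\begin{prop}\label{Pbypass}
There are $C,c>0$ and a rule selecting a geodesic $\gamma$ from $0$ to $x$, when one exists, with the following property. If $\ell\ge C$, $K\ge1$, and $x\in3\Zd$ is large enough in terms of $\ell$, then the expected number of edges of $\gamma$ skipped by some $K$-bypass of span at least $\ell$ is at most $CK\psi(\ell)^c|x|$.
\end{prop}

A small perturbation of the environment therefore changes a geodesic only locally. In Section~\ref{Scorner} we apply this to the translation of a half-space, and obtain the second key result.

\begin{prop}\label{Psmooth}
The norm $\mu$ whose unit ball is the asymptotic shape is differentiable outside the origin. Moreover, for $|v|=1$ and $0<|z|\le c$,
$$0\le\mu(v+z)-\mu(v)-\nabla\mu(v)\cdot z\le C|z|\,\psi(1/|z|)^c.$$
\end{prop}

Differentiability was recently obtained in the plane, for Gamma weights in~\cite{OAI} and for the corner growth model in~\cite{JRS}. We do not use these results. Our modulus is weak, but it is summable along the scales $r^{(6/5)^j}$, and this suffices to prove Theorems~\ref{Tber} and~\ref{Tric} in Section~\ref{Sfront}. Theorem~\ref{Twake} is proved in Section~\ref{Swake}.

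\section{The competition models}\label{Smodel}

We attach to the edges independent and identically distributed pairs $(\tau^1_e,\tau^2_e)$, with $\tau_e^2\le\tau_e^1$. Index $1$ stands for yellow and index $2$ for blue.
\begin{itemize}
\item In the Bernoulli model, $\omega_e$ is uniform on $[0,1]$ and $e$ is \emph{$p$-open} if $\omega_e\le p$. We set $\tau_e^1=1$ if $e$ is $p$-open and $\tau^2_e=1$ if $e$ is $q$-open. The other weights are infinite.
\item In the Richardson model, we may assume that $1=\lambda_1<\lambda_2$. We take $\tau_e^1$ and $\tau'_e$ independent and exponential, with rates $1$ and $\lambda_2-1$, and we set $\tau^2_e=\min(\tau^1_e,\tau'_e)$.
\end{itemize}
A site that receives color $i$ at time $t$ transmits it through each adjacent edge $e$ at time $t+\tau^i_e$, unless the other endpoint was infected strictly earlier. A site that receives both colors at once carries both; these are the green sites of~\cite{GM06}.

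An edge is used only from the endpoint infected first. The process is Markov, and given the present configuration its future can be generated with fresh weights. Only the \emph{active} sites then transmit: the newly infected ones in the Bernoulli model, and all infected ones in the Richardson model.

Let $D_i$ be the passage time for $\tau^i$, and let $T(x)=D_1(s_1,x)$.

\begin{lemma}\label{Lcoupling}
\begin{itemize}
\item[(a)] A site $x$ with $T(x)<\infty$ is infected by time $T(x)$. It cannot receive yellow before $T(x)$.
\item[(b)] Restart the process from a configuration with infected set $A$. Suppose that a walk leaves an active blue site, never returns to $A$, and reaches each of its other sites $z$ in a $\tau^2$-time smaller than $D_1(A,z)$. Then these sites become blue, and not yellow, no later than the walk reaches them.
\end{itemize}
\end{lemma}

\begin{proof}
Yellow travels with the weights $\tau^1$, so it cannot reach $z$ before $T(z)$ in (a), or before $D_1(A,z)$ in (b). The rest follows by induction, along a $\tau^1$-geodesic from $s_1$ in (a), and along the walk in (b).
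\end{proof}

Let $\mu_i$ be the norm associated with $\tau^i$. Under the assumptions of Theorem~\ref{Tber} or Theorem~\ref{Tric}, there is $\delta>0$ such that
\begin{equation}\label{strict}
\mu_2\le(1-4\delta)\mu_1.
\end{equation}
This is \cite[Proposition~1.3]{GM06} for the Bernoulli model (see also~\cite{Jac}). It follows from scaling for the Richardson model.

\section{Passage times and regular sites}\label{Sprimer}

Consider a single family of weights, either exponential or \emph{Bernoulli}, that is, equal to $1$ with probability $p>p_c$ and infinite otherwise. We write $D$ for the passage time, $\mu$ for its norm, and $x\lr y$ when $D(x,y)<\infty$. The infinite cluster of edges of finite weight is $C^\infty$, and $y^*$ is a site of $C^\infty$ closest to $y\in\Rd$. The $\ell^1$ norm is $|\cdot|$, with balls $B(x,r)$. Up to Section~\ref{Sfront} included, the constants $C,c>0$ depend only on $d$ and on the laws of the weights.

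We use the following facts.
\begin{itemize}
\item For $C\log(2+|y|)\le u\le\sqrt{|y|}$,
$$\P\big(0\lr y,\ |D(0,y)-\mu(y)|>u\sqrt{|y|}\big)\le Ce^{-cu}.$$
See \cite{GM10} for Bernoulli weights and \cite{Kes93,Ale} for exponential ones.
\item For $u\ge C|y|$, the probability that a geodesic from $0$ to $y$ exists and has time or number of edges larger than $u$ is at most $Ce^{-cu}$. See~\cite{AP,Kes93}.
\item The diameter of the cluster of $0$, when finite, and the distance $|0^*|$ have exponential tails. See \cite[Section~3]{GM06}.
\item For some $c_0>0$, the probability that a self-avoiding path of $r$ edges from $0$ has time less than $c_0r$ is at most $e^{-r}$. This is a union bound.
\end{itemize}

We also use the pattern theorem of Jacquet~\cite{Jac}. Fix a box, two of its boundary sites, and an event of positive probability for the weights in the box, on which these sites are joined inside the box in finite time. For Bernoulli weights, assume that $p<\pcf$ and that the sites lie on different faces. Then, outside an event of probability $Ce^{-c|y|}$, every geodesic from $0$ to $y$ runs through at least $c|y|$ translates of the box on which the event occurs, from one marked site to the other.

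\subsubsection*{Regular sites}
A site $x$ is \emph{regular at scale $r$} if:
\begin{itemize}
\item[(R1)] every site of $B(x,r)$ is within $\sqrt r$ of $C^\infty$, and every finite cluster meeting $B(x,r)$ has diameter less than $\sqrt r$;
\item[(R2)] $|D(y,z)-\mu(z-y)|\le r^{2/3}$ for all $y,z\in C^\infty\cap B(x,r)$;
\item[(R3)] every self-avoiding path of $r$ edges from $x$ has time at least $c_0r$.
\end{itemize}
By the facts above, this fails with probability at most $C\exp(-r^c)$.

Suppose that $x$ is regular at all scales $r'\ge r$, with $r\ge C$. Then geodesics between sites of $B(x,r)$ stay in $B(x,Cr)$, by (R2) at the scale of their farthest point. Moreover, for $y,z\in B(x,r)$,
\begin{equation}\label{star}
|D(y^*,z^*)-\mu(z-y)|\le Cr^{2/3},
\end{equation}
and geodesics from $y^*$ to $z^*$ stay within $C(|z-y|+r^{2/3})$ of $y$.

Regularity at scale $r'$ has a local version: use only the edges of $B(x,r'^2)$, and call a cluster infinite when it reaches the boundary of this ball. By (R1) and the farthest point argument, regularity at all scales $r'\ge r$ is the same event in both versions.

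A family of events $E(x,r)$ is \emph{rare} if $E(x,r)$ depends only on the edges of $B(x,Cr^2)$ and has probability at most $Cr^{-10d^2}$. Its \emph{radius} $\rho(x)$ is the least integer above a fixed large constant such that no $E(x,r)$ with $r\ge\rho(x)$ occurs. The failures of local regularity form a rare family, and a finite union of rare families is rare. Our family will always contain these failures, and we enlarge it when needed. Thus $x$ is regular at all scales $r\ge\rho(x)$.

The next lemma is a standard estimate on greedy paths; compare Martin~\cite{Mar}.

\begin{lemma}\label{Lanimal}
\begin{itemize}
\item[(a)] Let $E(x)$ be events of probability at most $\epsilon$, depending on the edges of $B(x,R)$, $R\ge1$. Let $N_n$ be the largest number of sites where $E(x)$ occurs on a self-avoiding path of $n$ edges from $0$. Then $\E N_n\le CR^d\epsilon^{1/d}n$ and, for $u\ge1$,
$$\P\big(N_n>CR^d(\epsilon^{1/d}n+u)\big)\le CR^de^{-u}.$$
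\item[(b)] Almost surely, along every infinite self-avoiding path, the sites with $\rho>r$ have upper density at most $Cr^{-10}$.
\item[(c)] For any choice of a geodesic $\gamma$ from $0$ to $x\ne0$,
$$\E\big[\#\{z\in\gamma:\ \rho(z)>r\};\ 0\lr x\big]\le C|x|r^{-10}.$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $l=\lceil\epsilon^{-1/d}\rceil$. The path is covered by $n/l+1$ balls of radius $Cl$ centered in $l\Zd$, which can be chosen in at most $C^{n/l+1}$ ways. Split $\Zd$ into $CR^d$ classes within which the events are independent. For a given covering and a given class, the number $X$ of events that occur satisfies $\E e^X\le e^{C(n/l+1)}$. A union bound gives the tail estimate, and also the mean when $n\ge l$. When $n<l$, use $\E N_n\le Cn^d\epsilon$.

(b) For $E(x,r')$, the factor $R^d\epsilon^{1/d}$ is at most $Cr'^{-16}$. Apply (a) with $u=\log^2n$ to the scales $r\le r'\le n^{1/(4d)}$. By the Borel--Cantelli lemma, for large $n$ all these bounds hold and no event of a larger scale occurs in $B(0,n)$. The terms in $u$ add up to $o(n)$.

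(c) By (a) and the tail of the length of $\gamma$, the geodesics with between $2^k|x|$ and $2^{k+1}|x|$ edges contribute at most $C2^k|x|\min(r^{-15},e^{-c2^k})$. Sum over $k\ge0$.
\end{proof}

\section{Geodesics have few long bypasses}\label{Sbypass}

In this section and the next, the weights are exponential of rate $1$, or Bernoulli with $p_c<p<\pcf$.

\step{Idea of the proof.} Long bypasses force a geodesic to be faster than local competition alone would require. Slowing down a piece of it then produces a much more likely environment. But a piece of geodesic is determined by its two ends, so only a polynomial factor can be gained in this way. We transfer delays from one part of the geodesic to another, at many scales at once, and conclude that bypasses of intermediate span must often block the transfer. This cannot happen in too many ranges of scales.

\subsection{Switches}

For exponential weights, an edge is a \emph{switch} if $\tau_e<4$. It is \emph{slow} if $\tau_e\ge2$, and \emph{fast} otherwise.

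For Bernoulli weights, let $y\in3\Zd$. The edge $\{y,y+e_1\}$ is a switch if the detour $y,\ y+e_2,\ y+e_1+e_2,\ y+e_1$ is open and all other edges at its two inner sites are closed. These conditions involve no edge that could be a switch. We delete the detour, and give the switch weight $1$ if it is open (fast) and $3$ if it is closed (slow). Distances between the remaining sites are unchanged. Until the last line of this section, we work in this reduced graph.

In both cases, condition on the set of switches, on their weights modulo $2$, and on all other weights. The states of the switches are then independent, with a constant ratio $\chi=\P(\text{slow})/\P(\text{fast})$. Slowing a switch adds $2$ to its weight.

To break ties, fix positive numbers $\iota_e$ that are linearly independent over $\mathbb{Q}$. Compare paths first by their time, then by $\sum\iota_e$. \emph{The} geodesic is the best path. Its subpaths are the geodesics between their ends.

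There is $\theta>0$ such that, outside an event of probability $Ce^{-cr}$, every geodesic of $r$ edges from a given site contains at least $\theta r$ slow switches. Indeed its ends are at distance at least $cr$, outside such an event, and the pattern theorem applies. For exponential weights the pattern is one edge. For Bernoulli weights it is a box whose open edges form a single path between opposite faces, with a detour as above for some interior $y$ in each class modulo $3$. We add the failures of the local version of this property to our rare family.

\subsection{The law of the switches on a geodesic}

Let $\gamma$ be the geodesic from $0$ to $x\in3\Zd$, with edges numbered $1,\dots,N$. Put $\sigma_i=1$ if edge $i$ is a slow switch, and $\sigma_i=0$ otherwise.

A self-avoiding path is the geodesic if and only if each of its subpaths is better than all the bypasses that skip it. Indeed, any competitor splits into edges of the path and bypasses. Hence, given $\gamma$ and everything except the states of its switches, the law of $\sigma$ is proportional to $\chi^{\sum\sigma_i}$ on a set of the form
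$$\Big\{\sigma:\ \sum_{i\in I}\sigma_i\le d_I\text{ for every interval }I\Big\},\qquad d_I\in\Z_+\cup\{\infty\}.$$
The \emph{slack} of $I$ is $d_I-\sum_{i\in I}\sigma_i$, and $I$ is \emph{tight} if its slack is zero. An interval skipped by a $K$-bypass has slack at most $K$.

Let $r_i\le\infty$ be the length of the shortest tight interval containing $i$. For $1\le\ell<\infty$, set
$$u_i^\ell=\chi\1\{i\text{ is a fast switch},\ r_i>\ell\},\qquad u_i^\infty=\lim_{\ell\to\infty}u_i^\ell,$$
$$A_{ik}=\chi\sigma_k\1\{i\text{ is a fast switch, and every tight interval containing $i$ contains }k\}.$$
Write $\sigma^i$ and $\sigma^{ik}$ for $\sigma$ with the indicated switches flipped. The form of the conditional law gives, for every $f$,
\begin{equation}\label{balance}
\E[u_i^\infty f(\sigma)]=\E[\sigma_if(\sigma^i)],\qquad
\E[A_{ik}f(\sigma^{ik})]=\E[A_{ki}f(\sigma)].
\end{equation}

For a quantity $f_t$ attached to the indices of $\gamma$, put
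$$\av f=\frac1{|x|}\,\E\Big[\sum_tf_t;\ 0\lr x\Big].$$
Note that $\av1\le C$. If $f_t$ involves a window around $t$, we sum only over the $t$ whose window lies in $[1,N]$. All windows are fixed before $x$ tends to infinity, so the boundary errors are $o(1)$, and we absorb them in the other errors. By Lemma~\ref{Lanimal}(c),
\begin{equation}\label{dense}
\av{\1\{\sigma_{t+1}+\dots+\sigma_{t+r}<\theta r\}}\le Cr^{-10}.
\end{equation}

By \eqref{balance}, $\av{u^\infty}=\av\sigma$. The quantity to be bounded is
$$\beta(\ell)=\av{u^\ell-\sigma}=\av{u^\ell-u^\infty},$$
which is nonnegative and nonincreasing. Fix integers $5\le M\le m$, and put
$$\Delta=\beta(2^m)-\beta(2^{4m}).$$
The index $j$ will range over $2m\le j<3m$.

\begin{lemma}\label{Lends}
Let $b_i^j$ be the indicator that $i$ is a fast switch, that $r_i>2^{j-M}$, and that some tight interval containing $i$ has an end within $2^{j+2}$ of $i$. Then
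$$\sum_j\av{b^j}\le C(M\Delta+2^{-M}).$$
\end{lemma}

\begin{proof}
The indices with $r_i\le2^{j+M}$ contribute at most
$$\chi^{-1}\sum_j\big(\beta(2^{j-M})-\beta(2^{j+M})\big)\le CM\Delta.$$
Put $R=2^{j+M}$ and $h=2^{j+2}\le R/8$. Let $i$ be a fast switch with $r_i>R$, contained in a tight interval $I$ with $\max I\le i+h$. Left ends are treated in the same way.

Choose slow switches $k\in[i-R/2,i-R/4]$ and $k'\in[i+R/4,i+R/2]$. By \eqref{dense}, there are at least $cR^2$ choices, except for indices $i$ of mass $CR^{-10}$. Let $\sigma'$ be obtained by flipping $i$, $k$ and $k'$. Every tight interval containing $i$ contains $k$ or $k'$, so $\sigma'$ is admissible. Its probability is $1/\chi$ times that of $\sigma$.

An interval that contains $k$ and is tight for $\sigma'$ must contain $i$, and $I$ is such an interval. Let $g_k(\sigma')$ be the smallest right end of these intervals. Then $g_k(\sigma')\in[i,i+h]$. So, given $\sigma'$ and $k$, there are at most $h+1$ choices for $i$ and $R$ choices for $k'$. The mass of the indices $i$ is therefore at most
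$$C\,\frac hR\,\av{\1\{R/4\le g_k-k\le R\}}+CR^{-10}.$$
For each $k$, the indicator is nonzero for at most three values of $j$. Summing over $j$ gives $C2^{-M}$.
\end{proof}

\subsection{Transferring delays}

Given an index $t$, consider the blocks
$$I_j^-=(t-2^{j+1},t-2^j],\qquad I_j^+=(t+2^j,t+2^{j+1}].$$
Let $\bar\sigma_j^\pm$, $\bar b_j^\pm$ and $\bar u_j^\pm$ be the averages over $I_j^\pm$ of $\sigma_i$, $b_i^j$ and $u_i^{2^{j-M}}$. For $i\in I_j^-$ and $k\in I_j^+$, set
$$w_{ik}=\frac{4^{-j}A_{ik}}{\max(\bar\sigma_j^+,\theta)},\qquad
w'_{ki}=\frac{4^{-j}A_{ki}}{\max(\bar\sigma_j^++2^{-j},\theta)}.$$
Thus $w_{ik}$ is a rate at which we move a delay from $k$ to $i$, and $w'_{ki}(\sigma^{ik})=w_{ik}(\sigma)$ whenever this move is allowed. Put $Y=\sum w_{ik}-\sum w'_{ki}$, where the sums run over all $j$, $i\in I^-_j$ and $k\in I_j^+$. By \eqref{balance}, for every $f$,
\begin{equation}\label{parts}
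\Big\langle\sum w_{ik}\big(f(\sigma)-f(\sigma^{ik})\big)\Big\rangle=\av{Yf}.
\end{equation}

The next lemma says that the transfer and its reverse have nearly the same total rate. The argument is in the spirit of Kesten's ratio theorem for self-avoiding walks~\cite{Kes63}.

\begin{lemma}\label{Lflow}
We have $\av{|Y|}\le C(M\Delta+2^{-M/2})$ and
\begin{equation}\label{drift}
\Big\langle\sum w_{ik}-\sum_j\bar\sigma_j^-\Big\rangle\ge m\beta(2^{4m})-C(M\Delta+2^{-M}).
\end{equation}
\end{lemma}

\begin{proof}
Let $i\in I_j^-$ and $k\in I_j^+$, or conversely. Then $2^j<|i-k|\le2^{j+2}$, so
\begin{equation}\label{approx}
0\le u_i^{2^{j-M}}\sigma_k-A_{ik}\le\chi b_i^j.
\end{equation}
When $\bar\sigma_j^+\ge\theta$, the rates $w_{ik}$ of scale $j$ thus add up to at least $\bar u_j^--C\bar b_j^-$. With \eqref{dense} and Lemma~\ref{Lends}, this gives \eqref{drift}.

Now let
$$Z=\sum_j\frac{\bar u_j^-\bar\sigma_j^+-\bar u_j^+\bar\sigma_j^-}{\max(\bar\sigma_j^+,\theta)}.$$
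By \eqref{approx}, $|Y-Z|\le C\sum_j(\bar b_j^-+\bar b_j^++2^{-j})$. Hence
\begin{equation}\label{YZ}
\av{|Y-Z|}\le C(M\Delta+2^{-M}).
\end{equation}
We claim that $Z$ varies slowly, in the sense that
\begin{equation}\label{slow}
\Big\langle\sum w_{ik}|Z(\sigma)-Z(\sigma^{ik})|\Big\rangle\le C2^{-M}.
\end{equation}
Changing one term in an average of scale $j$ changes $Z$ by at most $C2^{-j}$. So the terms of index $i$ or $k$ contribute at most $C\sum_j2^{-j}$.

Consider another index $l\in I^\pm_j$. Suppose that $u_l^{2^{j-M}}$ passes from $0$ to $\chi$ in the move. Then a shortest tight interval containing $l$ ceases to be tight, so $|k-l|<r_l\le2^{j-M}$. Such an index $k$ lies in a block of scale at least $j-1$, so $\sum_iw_{ik}\le C2^{-j}$. These changes therefore contribute at most
$$C\sum_j\Big\langle\sum_{l\in I_j^\pm}4^{-j}r_l\1\{r_l\le2^{j-M}\}\Big\rangle
\le C\Big\langle\sum_j2^{-j}r_t\1\{r_t\le2^{j-M}\}\Big\rangle\le C2^{-M}.$$
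A change from $\chi$ to $0$ is a change from $0$ to $\chi$ for the reverse move. By \eqref{balance}, it is bounded in the same way with the rates $w'$. This proves \eqref{slow}.

Let $\eta=2^{-M/2}$, and let $f$ be $Z/\eta$ truncated to $[-1,1]$. By \eqref{parts} and \eqref{slow}, $\av{Yf}\le C\eta$. Since $|Z|\le\eta+Zf$, we have $|Y|\le\eta+Yf+2|Y-Z|$. We conclude with \eqref{YZ}.
\end{proof}

\begin{lemma}\label{Lentropy}
$\beta(2^{4m})\le C(M\Delta+2^{-M/2}+1/m)$.
\end{lemma}

\begin{proof}
Let $r=2^{3m}$, and let $\pi$ be the subpath of $\gamma$ with indices in $(t-r,t]$. Put $\alpha_i=2^{-j}$ for $i\in I_j^-$, and $\alpha_i=0$ for the other indices.

Consider all the configurations in which $\pi$ is the geodesic between its own ends. Speeding up a switch of $\pi$ preserves this property. Put $v_i=\chi$ if $i$ is a fast switch of $\pi$ and slowing it also preserves the property, and $v_i=0$ otherwise. Define $\Psi$ on these configurations, by induction on the number of fast switches of $\pi$, through
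\begin{equation}\label{Psi}
\Big(1+\sum_i\alpha_i\sigma_i\Big)\Psi(\sigma)=1+\sum_i\alpha_iv_i\Psi(\sigma^i).
\end{equation}
Note that $\Psi\ge1/(m+1)$, and that $\Psi$ increases when more slowdowns are allowed.

\step{Step 1. Size of $\Psi$.} The same definition applies to the geodesic between two fixed sites $y,z$, when it has $r$ edges. Condition on this geodesic and on everything except the states of its switches. The first identity in \eqref{balance}, applied to it, shows that the two sums in \eqref{Psi} cancel in mean. So $\Psi$ has conditional mean $1$. In particular $\Psi\le C^r$.

All this remains true if only paths in $B(y,r^2)$ are allowed to compete, and this restriction can only increase $\Psi$. By Markov's inequality, the events that the restricted $\Psi$ exceeds $r^{11d^2}$ for some $z$ form a rare family. By Lemma~\ref{Lanimal}(c), the function $F=\log\Psi$ thus satisfies $|F|\le Cm$, except for indices $t$ of mass $Cr^{-10}$. Everywhere $|F|\le Cr$ and $|Y|\le Cm$. Therefore
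\begin{equation}\label{FY}
\av{YF}\le Cm\av{|Y|}+C.
\end{equation}

\step{Step 2. The transfer decreases $\Psi$.} Suppose that $w_{ik}>0$. Then $\gamma$, and hence $\pi$, is a geodesic for $\sigma^{ik}$. The switch $k$ is not on $\pi$, so slowing it again can only handicap the competitors of $\pi$. Thus $v_i=\chi$ and $\Psi(\sigma^i)\ge\Psi(\sigma^{ik})$. It follows also that $\sum_kw_{ik}\le\alpha_iv_i$. Dividing \eqref{Psi} by $\Psi(\sigma)$, we get
$$1+\sum_j\bar\sigma_j^-\ge\sum w_{ik}e^{F(\sigma^{ik})-F(\sigma)}\ge\sum w_{ik}\big(1+F(\sigma^{ik})-F(\sigma)\big).$$
By \eqref{parts}, the left-hand side of \eqref{drift} is therefore at most $C+\av{YF}$. Combine this with \eqref{FY} and Lemma~\ref{Lflow}, and divide by $m$.
\end{proof}

\subsection{Proof of Proposition~\ref{Pbypass}}

\step{Step 1. Decay of $\beta$.} Let $\beta_k=\beta(2^{4^k})$. Take $n$ large and $M=\lfloor\sqrt n\rfloor$. For $n/2\le k<n$, Lemma~\ref{Lentropy} with $m=4^k$ gives $\beta_{k+1}\le CM(\beta_k-\beta_{k+1})+\eta$, where $\eta=C2^{-M/2}$. Equivalently,
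$$\beta_{k+1}-\eta\le\frac{CM}{1+CM}\,(\beta_k-\eta).$$
Hence $\beta_n\le Ce^{-c\sqrt n}$. By monotonicity, $\beta(\ell)\le C\psi(\ell)^c$ as soon as $x$ is large in terms of $\ell$.

\step{Step 2. Small slacks.} Let bars now denote averages over $W=(t-\ell,t+\ell]$. Put $V=\bar u^\infty-\bar\sigma$ and $V'=\bar u^{\sqrt\ell}-\bar\sigma$. By \eqref{balance},
\begin{equation}\label{single}
\av{Vf}=\Big\langle\frac1{2\ell}\sum_{i\in W}\sigma_i\big(f(\sigma^i)-f(\sigma)\big)\Big\rangle.
\end{equation}
One flip changes $V'$ by at most $C/\sqrt\ell$, so $\av{VV'}\le C/\sqrt\ell$. Also $\av{|V-V'|}\le\beta(\sqrt\ell)$. Hence $\av{V^2}\le C\psi(\ell)^c$.

Let $S_t$ be the smallest slack of an interval containing $W$. Speeding up a switch of $W$ increases $S_t$ by one. With $f=\min(S_t,K+1)$, the identity \eqref{single} gives $\av{\bar\sigma\1\{S_t\le K\}}\le(K+1)\av{|V|}$. By \eqref{dense},
$$\av{\1\{S_t\le K\}}\le CK\psi(\ell)^c.$$
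If an edge $i$ is skipped by a $K$-bypass of span at least $3\ell$, then $S_t\le K$ for at least $\ell$ indices $t$ within $3\ell$ of $i$. Such edges thus have mass at most $CK\psi(\ell)^c$. Finally, restoring the detours multiplies spans and numbers of edges by at most $3$. \qed

\section{The asymptotic shape has no corners}\label{Scorner}

\step{Idea of the proof.} Cut space along a hyperplane and translate one half by a vector $w$. By Proposition~\ref{Pbypass}, the new geodesic is usually a local repair of the old one. The costs of the repairs for $w$ and for $-w$ are then opposite. Being local, the repairs can be made at many hyperplanes at once, and this compares the slopes of $\mu$ in the directions $w$ and $-w$.

\smallskip
Fix $v$ with $|v|=1$, and $\xi$ such that $\xi\cdot v=\mu(v)$ and $\xi\cdot z\le\mu(z)$ for all $z$. The constants will not depend on $v$ or $\xi$. Let $x\in3\Zd$ be at bounded distance from $nv$, with $n\to\infty$. Let $\gamma=(\gamma_0,\dots,\gamma_N)$ be the selected geodesic from $0$ to $x$, in the original graph. We keep the notation $\av\cdot$.

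\subsection{Geodesics seldom turn back}

\begin{lemma}\label{Lback}
Let $R_t$ be the least $r\ge\rho(\gamma_t)$ such that $\xi\cdot(\gamma_s-\gamma_t)/(s-t)\ge c_0/2$ for all $s\in[0,N]$ with $|s-t|\ge r$. Then $\av{\1\{R_t>r\}}\le Cr^{-1/3}$.
\end{lemma}

\begin{proof}
Extend $\gamma$ by constants outside $[0,N]$. For $s\le t$, put
$$g(s,t)=D(\gamma_s,\gamma_t)-\xi\cdot(\gamma_t-\gamma_s).$$
This function is additive. On subintervals of $[t-r,t+r]$ it is at least $-Cr$, and at least $-Cr^{2/3}$ if $\rho(\gamma_t)\le r$. The sum $\sum_{t\in\Z}g(t-r,t+r)=2rg(0,N)$ has mean at most $Crn^{2/3}$ on $\{0\lr x\}$. With Lemma~\ref{Lanimal}(c), we obtain $\av{g(t-r,t+r)^+}\le Cr^{2/3}$ for $r\le Cn$.

Outside a set of indices of mass $Cr^{-1/3}$, we thus have $\rho(\gamma_t)\le r/2$ and $g(t-r,t+r)\le c_0r/8$. For large $r$, it follows that $g\le c_0r/4$ on all subintervals. By (R3), the required inequality then holds for $r/2\le|s-t|\le r$. Sum over dyadic scales. A scale $r>Cn$ matters only if $N\ge r/2$, which has probability at most $Ce^{-cr}$.
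\end{proof}

Choose $\nu\in\Zd$, in a fixed finite set, with direction close to that of $\xi$. Since $|\gamma_s-\gamma_t|\le|s-t|$, we can ensure that $\nu\cdot v\ge c$ and
\begin{equation}\label{trans}
\nu\cdot(\gamma_s-\gamma_t)/(s-t)\ge c\qquad\text{for }|s-t|\ge R_t.
\end{equation}
For each $\nu$, fix a basis of $\nu^\perp$ made of vectors of $3\Zd$. Let $w$ be one of them.

\subsection{Shearing the environment}

An edge $\{y,y'\}$ \emph{crosses the level} $h\in\Z$ if $\nu\cdot y<h\le\nu\cdot y'$. Fix a large integer $L$, and let $H$ be a single level or a class modulo $L$. Define
$$\Phi_H(y)=y+k(y)w,$$
where $k(y)$ is the number of levels of $H$ crossed from $0$ to $y$, counted with sign. Translate each edge by the same vector as its endpoint with the smaller value of $\nu\cdot y$. This permutes the edges, and turns $\tau$ into an environment $\Phi_H\tau$ with the same law. A path that crosses no level of $H$ is carried to a path with the same time.

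We enlarge our rare family so that $\Phi_H(y)$ is regular in $\Phi_H\tau$ at all scales $r\ge\rho(y)$, whenever an edge at $y$ crosses a level of $H$. We do the same for the shears by $-w$. For each $y$ this concerns boundedly many shears, each of which distorts distances by a bounded factor. So the constants do not depend on $L$.

For $1\le h\le\nu\cdot x$, let $D'$ be the passage time in $\tau'=\Phi_h\tau$, and let $\gamma'$ be the selected geodesic from $0$ to $x+w$ in $\tau'$. The level $h$ is \emph{good} if $\gamma$ and $\gamma'$ exist and have subpaths such that:
\begin{itemize}
\item they join $y$ to $z$ and $y$ to $z+w$ respectively, for some sites $y,z$;
\item they contain all the crossings of $h$ by $\gamma$ and by $\gamma'$;
\item on both of them, the scalar product with $\nu$ stays within $L/3$ of $h$.
\end{itemize}
The remaining parts of $\gamma$ and $\gamma'$ are then available in both environments. So the times of the two subpaths differ by $D'(0,x+w)-D(0,x)$. Let $X_h$ be this difference if $h$ is good, and $0$ otherwise.

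\begin{lemma}\label{Lgood}
For large $n$,
$$\sum_{h=1}^{\nu\cdot x}\P(\gamma\text{ or }\gamma'\text{ exists, and $h$ is not good})\le Cn\psi(L)^c.$$
\end{lemma}

\begin{proof}
Let $\ell=\lfloor\sqrt L\rfloor$, let $\epsilon$ be the factor $\psi(\ell)^c$ of Proposition~\ref{Pbypass}, and let $R=\lceil\epsilon^{-1/2}\rceil$, which is much smaller than $\ell$. We discard the levels within $L$ of $0$ or of $\nu\cdot x$.

Suppose that $\gamma$ exists and that its first crossing of $h$ has an index $t$ with $R_t\le R$. By \eqref{trans}, $\gamma$ is below $h$ up to $\gamma_{t-R}$, and above $h$ from $\gamma_{t+R}$ on. The sites $\gamma_{t-R}$ and $\gamma_{t+R}+w$ thus have large clusters in $\tau'$. By (R1) and (R2), they are joined in $\tau'$ by a path of time and diameter at most $CR$. Hence $\gamma'$ exists and $D'(0,x+w)\le D(0,x)+CR$. The symmetric statement holds for $\gamma'$ and its first crossing $t'$.

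Each edge crosses boundedly many levels, and $\tau'$ has the law of $\tau$. By Lemma~\ref{Lback}, applied to $x$ and to $x+w$, we may therefore assume that both geodesics exist and that both first crossings have radius at most $R$. This costs $CnR^{-1/3}$ in the sum.

The repair of $\gamma'$ is then a walk $\pi$ from $0$ to $x$ in $\tau$, of time at most $D(0,x)+CR$. All its excursions away from $\gamma$ are $CR$-bypasses. At a further cost $CnR\epsilon$, we may assume that neither edge $t\pm2\ell$ of $\gamma$ is skipped by a $CR$-bypass of span at least $\ell$. Then $\pi$ visits sites $y=\gamma_s$ and $z=\gamma_{s'}$ with $t-s$ and $s'-t$ in $[\ell,3\ell]$.

By \eqref{trans}, $y$ lies at least $c\ell$ below $h$ and $z$ at least $c\ell$ above it. They are thus outside the repaired part of $\pi$, so $y$ and $z+w$ belong to $\gamma'$. By \eqref{trans} for $\gamma'$, their indices are within $C\ell$ of $t'$. Hence $h$ is good.
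\end{proof}

\subsection{Proof of Proposition~\ref{Psmooth}}

Let $H$ be a class modulo $L$. We transform $\gamma$ into a path of $\hat\tau=\Phi_H\tau$. Near each level $h\in H$, this environment is a translate of $\Phi_h\tau$. At each good level of $H$, replace the subpath of $\gamma$ by that of $\gamma'$, at cost $X_h$. These replacements take place in disjoint slabs.

Let $\mathcal B_H$ be the set of indices of the edges of $\gamma$ that cross the other levels of $H$. Removing these edges leaves pieces that are paths of finite time in $\hat\tau$. A piece that is next to $t\in\mathcal B_H$ and lies in a finite cluster has diameter at most $C\rho(\gamma_t)$, by (R1). We bridge such pieces, and the removed edges, using \eqref{star} in $\hat\tau$. With $\hat D$ and the stars referring to $\hat\tau$, the triangle inequality gives
\begin{equation}\label{multi}
\hat D\big(0^*,\Phi_H(x)^*\big)\le D(0,x)+\sum_{h\in H}X_h+C\sum_{t\in\mathcal B_H}\rho(\gamma_t).
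\end{equation}
The only exception is when $0$ and $\Phi_H(x)$ lie in the same finite cluster, which has exponentially small probability.

Let $\mathcal B=\bigcup_H\mathcal B_H$. If an index with $R_t\le R$ crosses a level, this level is crossed at most $CR$ times, and lies within $CR$ of $[0,\nu\cdot x]$. By Lemmas~\ref{Lback} and~\ref{Lgood}, for every fixed $R$ and large $n$,
$$\av{\1\{t\in\mathcal B\}}\le CR^{-1/3}+CR\psi(L)^c.$$
Optimize in $R$ and use the Cauchy--Schwarz inequality with $\av{\rho(\gamma_t)^2}\le C$. We get $\av{\rho(\gamma_t)\1\{t\in\mathcal B\}}\le C\psi(L)^c$, with a smaller $c$.

Take the mean of \eqref{multi} on $\{0\lr x\}$, and average over the $L$ classes. With $\eta=\nu\cdot v/L$, we have $\Phi_H(x)=n(v+\eta w)+O(1)$. Also $\P(0\lr x)\to\P(0\in C^\infty)^2$. Hence
$$\P(0\in C^\infty)^2\big(\mu(v+\eta w)-\mu(v)\big)\le\frac1{nL}\sum_h\E X_h+\frac{C\psi(L)^c}L+o(1).$$
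Now repeat the argument for the geodesic from $0$ to $x+w$ and the shears by $-w$. The definition of a good level is symmetric, and $\Phi_h$ preserves the measure. We obtain the same bound for $\mu(v-\eta w)-\mu(v)$, with $-\E X_h$ in place of $\E X_h$. Adding the two bounds gives
$$\mu(v+\eta w)+\mu(v-\eta w)-2\mu(v)\le C\psi(L)^c/L.$$

The function $z\mapsto\mu(v+z)-\mu(v)-\xi\cdot z$ is convex and nonnegative. It is at most $C\psi(L)^c/L$ at $\pm\eta w$, for each vector $w$ of the basis, and it vanishes at $\pm v/L$. The convex hull of these points contains $B(0,c/L)$. Taking $L$ of order $1/|z|$ ends the proof. \qed

\smallskip
We record a consequence. If $\xi\cdot z\le\mu(z)$ for all $z$, then for $y\ne0$ and large $r$,
\begin{equation}\label{dual}
\mu(y)-\xi\cdot y\le|y|/r\quad\Longrightarrow\quad|\xi-\nabla\mu(y)|\le C\psi(r)^c.
\end{equation}
To see this, take $|y|=1$, and apply Proposition~\ref{Psmooth} to $\xi\cdot z\le\mu(y+z)-\mu(y)+1/r$ with $|z|=r^{-1/2}$.

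\section{Coexistence cannot happen at the front}\label{Sfront}

We return to the competition. From now on, $\rho$ takes into account the regularity of both $\tau^1$ and $\tau^2$, whose infinite clusters are $C_1^\infty\subset C_2^\infty$.

\subsection{The front is flat near a regular site}

The proof of the next lemma follows C.~Newman's argument for the straightness of geodesics~\cite{CN}, with smoothness in place of curvature.

\begin{lemma}\label{Lflat}
For each $\epsilon>0$ there is $r_\epsilon$ with the following property. Suppose that $s_1$ and $x\ne s_1$ belong to $C_1^\infty$, and that $R\ge\max(\rho(x),r_\epsilon)$. Then, with $\xi=\nabla\mu_1(x-s_1)$,
$$\forall y\in\Zd\qquad T(y)\ge T(x)+\xi\cdot(y-x)-\epsilon\max(|y-x|,R).$$
\end{lemma}

\begin{proof}
We may assume that $s_1=0$ and $y\in C_1^\infty$. Put $r=\max(|y-x|,R)$. If $r\ge|x|^{3/4}$, then (R2) at scale $r^{4/3}$ gives
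$$T(y)-T(x)\ge\mu_1(y)-\mu_1(x)-Cr^{8/9}\ge\xi\cdot(y-x)-Cr^{8/9}.$$

Otherwise, let $r_j=r^{(6/5)^j}$, and let $J\ge2$ be the first index with $r_J\ge|y|$. On a geodesic from $0$ to $y$, let $y_j$ be the last site at distance at least $r_j$ from $y$, for $1\le j<J$, and let $y_J=0$. Put $\xi_j=\nabla\mu_1(y-y_j)$. By (R2) at scale $2r_{j+1}$,
$$\mu_1(y-y_j)+\mu_1(y_j-y_{j+1})\le\xi_{j+1}\cdot(y-y_{j+1})+Cr_j^{4/5}.$$
Hence $\mu_1(y-y_j)-\xi_{j+1}\cdot(y-y_j)\le Cr_j^{4/5}$, and \eqref{dual} gives $|\xi_{j+1}-\xi_j|\le C\psi(r_j)^c$. Likewise $\mu_1(y)-\xi\cdot y\le Cr\le Cr^{-1/3}|y|$, so $|\xi-\xi_J|\le C\psi(r)^c$. Therefore
$$|\xi-\xi_1|\le C\sum_{j\ge0}\exp\Big(-c\sqrt{\log\log r+j\log(6/5)}\Big),$$
which tends to $0$ as $r\to\infty$. Finally, by (R2) and Proposition~\ref{Psmooth},
\begin{align*}
T(x)-T(y)&\le D_1(y_1,x)-D_1(y_1,y)\\
&\le\mu_1(x-y_1)-\mu_1(y-y_1)+Cr^{4/5}\le\xi_1\cdot(x-y)+o(r).\qedhere
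\end{align*}
\end{proof}

\subsection{Escape from a flat front}

For $v$ with $\mu_1(v)=1$, define the convex cone
$$\mathcal K_v=\{z:\ \nabla\mu_1(v)\cdot z\ge\epsilon|z|\}.$$
A finite configuration is \emph{$L$-favorable} if, for some site $y$ and some $v$, the cone $y+\mathcal K_v$ contains no infected site, and a path of at most $L$ empty sites joins $y$ to an active blue site.

The escape along a ray in the next proof is close to that of \cite[Section~4]{AEK}. The encirclement goes back to~\cite{HP00,GM06}.

\begin{lemma}\label{Lescape}
If $\epsilon$ is small enough, then for every $L$ there is $c_L>0$ such that, from any $L$-favorable configuration, yellow dies out with probability at least $c_L$.
\end{lemma}

\begin{proof}
Let $A$ be the infected set. Assume that $y=0$, and restart the process with fresh weights. Choose $r$ such that $\rho(0)\le r$ with probability at least $1/2$, and work on this event. Take $\epsilon$ and $\eta$ small in terms of $\delta$, then $h_0$ large, and put $h_k=(1+\eta)^kh_0$. Stars refer to $C_2^\infty$.

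\step{Step 1. Start.} The cone contains a coordinate direction well inside its interior. So a path of empty sites, with at most $L+h_0|v|+C\sqrt{h_0}$ edges, joins the active blue site to $(h_0v)^*$.

We modify the weights in a ball $B(0,Ch_0)$ that contains all edges touching this path. In the Bernoulli model, we set $(\tau^1,\tau^2)=(\infty,1)$ there. In the Richardson model, we add $1$ to each $\tau^1_e$, and resample the $\tau'_e$ conditionally on their sum being less than $1$. The law of the modified weights has a bounded density with respect to $\P$, uniformly in $A$ and $v$. It thus suffices to show that yellow dies out for the modified weights.

The modification does not decrease $\tau^1$, and adds less than $1$ to the $\tau^2$-time of any self-avoiding path. Blue now reaches $(h_0v)^*$ by time $(1-3\delta)h_0$. In the Bernoulli model, this uses $|v|\le\mu_2(v)\le1-4\delta$.

\step{Step 2. Escape.} Suppose that $\mu_1(z)=h\ge h_0$ and $\mu_1(z'-z)\le2\eta h$. By \eqref{star}, there is a path from $z^*$ to $z'^*$ of $\tau^2$-time at most $\mu_2(z'-z)+Ch^{2/3}$ that stays within $C\eta h$ of $z$. Call it a \emph{step}.

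Let $z$ be within $C\eta h$ of $hv$. Then $z\in\mathcal K_v$. Every $a\in A$ lies outside the cone, so
$$\mu_1(z-a)\ge(1-C\eta)h-\epsilon|a|,\qquad\text{while}\qquad|a|\le Ch+C\mu_1(z-a).$$
Hence $\mu_1(z-a)\ge(1-C\eta-C\epsilon)h$. By regularity at scale $C\mu_1(z-a)$, we get $D_1(A,z)\ge(1-\delta)h$.

By \eqref{strict}, the successive steps between the sites $(h_kv)^*$ arrive by time $(1-3\delta)h_k$. Lemma~\ref{Lcoupling}(b) shows that blue follows them. Summing their times, we see that $v$ is \emph{won}, meaning that blue reaches $(h_kv)^*$ by time $(1+o(1))\mu_2(h_kv)$ as $k\to\infty$.

\step{Step 3. Encirclement.} As $A$ is finite, $D_1(A,z)\ge(1-o(1))\mu_1(z)$ as $z\to\infty$. Let $v'$ be a won point of the unit sphere of $\mu_1$. For large $k$, one step takes blue to every $z\in C_2^\infty$ with $\mu_1(z-h_kv')\le2\eta h_k$, by time $(1-3\delta)h_k$, and ahead of yellow. If $v''$ is on the sphere and $\mu_1(v''-v')\le\eta$, blue can step to $(h_kv'')^*$ and continue radially. So $v''$ is won.

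By connectedness, the whole sphere is won. By compactness, only finitely many sites of $C_2^\infty$ are yellow. As $C_1^\infty\subset C_2^\infty$, yellow dies out.
\end{proof}

\subsection{Proof of Theorems~\ref{Tber} and~\ref{Tric}}

Fix $\epsilon$ as in Lemma~\ref{Lescape}, and an integer $R\ge r_\epsilon$.

\step{Step 1.} We show that, almost surely on the survival of yellow, only finitely many blue sites $x\in C_1^\infty$ have $\rho(x)\le R$.

If yellow survives, then $s_1\in C_1^\infty$. Let $x$ be such a site. It is infected at a time $t(x)\le T(x)$. Put $v=(x-s_1)/\mu_1(x-s_1)$. By Lemma~\ref{Lflat}, yellow cannot enter $x+\mathcal K_v$ before $t(x)-\epsilon R$. Let $t_0\le t(x)$ be the first time at which a site $y$ of this cone is infected, and consider the configuration just before $t_0$.
\begin{itemize}
\item If $t_0<t(x)-\epsilon R$, then $y$ is about to become blue. So it is next to an active blue site, and $y+\mathcal K_v\subset x+\mathcal K_v$ is empty.
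\item Otherwise, the empty part of a blue chain leading to $x$ joins $x$ to an active blue site. Its $\tau^2$-time is at most $\epsilon R$, so by (R3) it has at most $CR$ sites.
\end{itemize}
In both cases the configuration is $CR$-favorable.

Every point of $x+\mathcal K_v$ is at $\mu_1$-distance at least $\mu_1(x-s_1)$ from $s_1$. If there are infinitely many such $x$, the sequence of successive configurations is therefore $CR$-favorable infinitely often. By Lemma~\ref{Lescape} and L\'evy's zero--one law, yellow then dies out almost surely.

\step{Step 2.} Assume that yellow survives. By Step~1 and Lemma~\ref{Lanimal}(b), the sites of $C_1^\infty$ have upper density at most $CR^{-10}$ along every infinite blue chain. As $R$ is arbitrary, this density is zero. This proves Theorem~\ref{Tber}(i).

If blue survives, there is an infinite blue chain, by K\"onig's lemma. In the Richardson model $C_1^\infty=\Zd$, and Theorem~\ref{Tric} follows.

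\step{Step 3.} Let $d=2$. By duality, the probability that no $p$-open circuit in $B(x,r)$ surrounds $B(x,r/2)$ is at most $Ce^{-cr}$. Add these events to the rare family. If $\rho(x)\le r$, such a circuit exists, and it belongs to $C_p^\infty$ by (R1). An infinite self-avoiding path through $x$ meets it within $Cr^2$ steps. By Lemma~\ref{Lanimal}(b), every infinite self-avoiding path thus has positive lower density in $C_p^\infty$. With (i), this proves (ii).

\step{Step 4.} Let $d$ be arbitrary, and let $\rho$ refer to $\tau^1$ only. Fix $r$ such that the sites with $\rho>r$ have upper density at most $1/3$ along every infinite self-avoiding path. If $q-p$ is small, Lemma~\ref{Lanimal}(a) gives the same bound for the sites $x$ such that $B(x,r)$ contains an edge with $p<\omega_e\le q$. From any other site $x$, an infinite blue chain is $p$-open until it leaves $B(x,r)$, so $x\in C_p^\infty$ by (R1). With (i), this proves (iii). \qed

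\section{Coexistence in the wake: proof of Theorem~\ref{Twake}}\label{Swake}

In the three lemmas below, $p=a/(2d)$, $q=b/(2d)$ and $\zeta=\zeta(a)$. Recall that $a\zeta<1$. The constants may depend on $a$, but not on $d$.

We use three facts. First, $p_c\sim1/(2d)$ \cite{Kes90}. Second, $\P(0\in C_p^\infty)\ge(p-p_c)/p$ \cite{DCT}. Third, oriented site percolation on $\Z^k$ has critical parameter $O(1/k)$. Indeed, the second moment argument of~\cite{CD} bounds it by the probability that two independent oriented walks from $0$ meet again, which is $O(1/k)$.

\subsubsection*{Layers}
Write $\Zd=\Z^k\times\Z^{d-k}$. The copies of $\Z^{d-k}$ are \emph{layers}, and the edges between layers are \emph{vertical}. Suppose that each site is \emph{fertile} with probability at least $\pi$, and then designates $N$ sites of its layer. Suppose that this is decided independently in different layers, and that vertical edges are \emph{usable} independently, with probability $p'\le1/N$.

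Starting from a fertile site, explore the layers in the directions $+e_1,\dots,+e_k$, testing each layer at most once. A test looks for a usable edge leaving the $N$ designated sites, and asks that its other end be fertile. Given the past, it succeeds with probability at least $\pi Np'/2$. By comparison with oriented site percolation, the exploration goes on for ever with positive probability as soon as
\begin{equation}\label{layers}
\pi Np'\ge C/k.
\end{equation}

\subsection{The wake percolates}

\begin{lemma}\label{Lwake}
If $b\zeta>1$ and $d$ is large, the wake has an infinite component.
\end{lemma}

\begin{proof}
Realize the $q$-open edges as the union of the $p$-open edges and of independent \emph{extra} edges, of density $(q-p)/(1-p)$. Take $k=\lfloor\alpha^2d\rfloor$, with $\alpha$ small.

Delete each site independently with probability $\alpha$. Call a site \emph{clean} if it is not deleted and has no $p$-open vertical edge. As in~\cite{LSS}, the deletions give a domination. Fix a site $y$, and condition on which other sites are clean. The odds that a given vertical edge $\{y,y'\}$ is $p$-open are multiplied by at most $1/\alpha$, because $y'$ fails to be clean with probability at least $\alpha$ in any case. So $y$ is clean with conditional probability at least $1-C\alpha$. The clean sites thus contain an independent set of that density, and we keep only this set.

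Call a site \emph{sheltered} if its $p$-cluster within its layer is finite and clean. Sheltered sites are not in $C_p^\infty$. Call a site fertile if $q$-open paths of sheltered sites of its layer join it to $N$ sites, which it designates.

As $d\to\infty$, the $q$-cluster of a site in its layer converges locally to a Poisson Galton--Watson tree. The mean numbers of $p$-open and extra edges at a site are $a(1-\alpha^2)$ and $(b-a)(1-\alpha^2)$. In this tree, the finite clean $p$-clusters, joined by extra edges, form a branching process. If $\mathcal C$ is the $p$-cluster of the root, its mean offspring is
$$(b-a)(1-\alpha^2)\,\E\big[\#\mathcal C;\ \mathcal C\text{ finite and clean}\big].$$
By Fatou's lemma, the lower limit of this mean as $\alpha\to0$ is at least $(b-a)\zeta/(1-a\zeta)$, which exceeds $1$.

Fix $\alpha$ for which the process is supercritical. There is then $\pi>0$ such that, for every $N$, sites are fertile with probability at least $\pi$ when $d$ is large. Declare the extra vertical edges usable. For large $N$, condition \eqref{layers} holds, and we conclude by ergodicity.
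\end{proof}

\subsection{The wake is slow}

Fix an integer $g$ with $a(1-3/g)>1$, and define the linear form
$$\phi(x)=\sum_{i\le d/g}x_i\log(ed/i).$$

\begin{lemma}\label{Lspeed}
If $d$ is large and $x_1\ge\dots\ge x_d\ge0$, then $\mu_1(x)\le C\phi(x)$.
\end{lemma}

\begin{proof}
Let $f_k=e_1+\dots+e_k$. We claim that $\mu_1(f_k)\le Ck\log(ed/k)$.

First let $k_0\le k\le d/g$, where $k_0$ is a large constant. Explore the $p$-cluster of a site in its layer, breadth first, until $N\le d/g$ sites are found. Each explored site has at least $2d(1-2/g)$ undiscovered neighbors. So the exploration dominates a binomial branching process with mean at least $a(1-3/g)>1$. By the second moment inequality, it finds $N$ sites within distance $C\log(2N)$ with probability at least $c$.

Call the site fertile in that case, and declare the $p$-open vertical edges usable. Condition \eqref{layers} holds with $N=\lceil Cd/k\rceil$, and this value is allowed if $k_0$ is large. With positive probability, there is thus an infinite $p$-open path along which $x_1+\dots+x_k$ gains one unit every $C\log(ed/k)$ edges. Hence some $y$ with $y_1+\dots+y_k=1$ satisfies $\mu_1(y)\le C\log(ed/k)$.

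Average $y$ over the permutations of the first $k$ coordinates and the sign changes of the others. By convexity, we obtain the claim. It extends to $k<k_0$ because $\mu_1(f_k)\le\mu_1(f_{k_0})$, and to $k>d/g$ by the triangle inequality.

Write $x=\sum_k(x_k-x_{k+1})f_k$, with $x_{d+1}=0$. Since $k\log(ed/k)\le\sum_{i\le k}\log(ed/i)$, we get $\mu_1(x)\le C\sum_ix_i\log(ed/i)$. The terms of this sum decrease, so it is at most $2g\phi(x)$.
\end{proof}

\begin{lemma}\label{Lslow}
There is $b>1/\zeta$ such that the following holds for large $d$ and some $\kappa=\kappa(d)>0$. Almost surely, for large $n$, every $q$-open self-avoiding path of $n$ edges from $0$ with at most $\kappa n$ sites in $C_p^\infty$ ends at a site $x$ with $\mu_1(x)\le n/2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lspeed} and symmetry, it suffices to exclude $\phi(x)\ge c_1n$, where $c_1>0$ depends only on $a$. For small $\eta>0$ and all $d$,
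$$\frac1{2d}\sum_{|y|=1}e^{\eta\phi(y)}\le1+C\eta^2\le e^{c_1\eta/4}.$$
Fix such an $\eta$, then $z\in(\zeta,1)$ and $b>1/\zeta$ with $bz\le e^{c_1\eta/8}$. Put $m=d^2$. Call a $p$-cluster \emph{small} if it has fewer than $d^{3g}$ sites. A \emph{fast block} is a $q$-open self-avoiding path of $m$ edges along which $\phi$ gains at least $c_1m/2$.

\step{Step 1. Small clusters.} Let $S$ be a set of $m+1$ sites. Explore the union of their $p$-clusters by testing, one at a time, the edges that lead to undiscovered sites. Suppose that this union has $t\le(m+1)d^{3g}$ sites. Then exactly $t-m-1$ tests succeed.

A finite subgraph of $\Zd$ embeds in a hypercube, so $t$ sites span at most $\frac12t\log_2t$ edges. Hence at least $(2d-\log_2t)t$ tests are made. By the Chernoff bound, this has probability at most
$$z^{m+1-t}\exp\big(-(1-o(1))a(1-z)t\big)\le z^{m+1}e^{-ct},$$
because $e^{-a(1-z)}<z$. So all the clusters of $S$ are small with probability at most $z^m$, even conditionally on the edges inside $S$.

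The probability that a given site starts a fast block whose sites all have small clusters is therefore at most
$$(bz)^me^{c_1\eta m/4}e^{-c_1\eta m/2}\le e^{-cd^2}.$$

\step{Step 2. Large clusters.} Split the coordinates into $g$ groups of size at most $d/g+1$. For a group $O$, an \emph{$O$-sheet} is obtained by fixing the coordinates in $O$ and those of index at most $d/g$. The form $\phi$ is constant on a sheet. By the choice of $g$, a site belongs to an infinite $p$-cluster of its sheet with probability at least $c$.

Explore the $p$-cluster of a site $y$ in a fixed order, until $d^{3g}$ sites are found. If the cluster is not small, these sites meet at least $d^3$ different $O$-sheets for some $O$. The first site found in each new $O$-sheet gives a fresh chance to percolate in that sheet. So the probability that the cluster is not small, and that none of these sites percolates in one of its sheets, is at most $g(1-c)^{d^3}$.

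\step{Step 3. Conclusion.} Call $y$ \emph{bad} if the event of Step~1 or that of Step~2 occurs at $y$. This has probability at most $e^{-cd^2}$. It depends only on the edges where $\phi$ is within $H=d^{3g+1}$ of $\phi(y)$. A fast block that avoids $C_p^\infty$ contains a bad site.

Take a path as in the statement, with $\phi(x)\ge c_1n$, and cut it into blocks of $m$ edges. The blocks that are not fast gain at most $c_1n/2$ in total. For small $\kappa$, those that meet $C_p^\infty$ gain at most $c_1n/4$. So, for large $n$, the values of $\phi$ swept by the remaining blocks cover a set of measure at least $c_1n/5$.

The path therefore visits $j=\lceil n/(dH)\rceil$ bad sites whose values of $\phi$ are at least $3H$ apart. The events that such sites are bad are independent. The number of sequences $y_0=0,y_1,\dots,y_j$ with $\sum|y_i-y_{i-1}|\le n$ is at most
$$e^j\Big(\sum_{y\in\Zd}e^{-j|y|/n}\Big)^j\le e^{Cjd\log d}.$$
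The probability that such a path exists is thus at most $\exp\big(j(Cd\log d-cd^2)\big)$. For large $d$, this is summable in $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{Twake}}

The wake decreases with $p$ and increases with $q$, and $\mu_1$ is nonincreasing in $p$. So (i) follows from Lemma~\ref{Lwake}, and the conclusion of Lemma~\ref{Lslow} holds whenever $2dp\ge a$ and $2dq\le b$. We use below that $T(x)\sim\mu_1(x)$ as $x\to\infty$ in $C_p^\infty$, when $s_1\in C_p^\infty$.

\step{Step 1.} Suppose that coexistence occurs, and let $(x_n)$ be an infinite blue chain. By Theorem~\ref{Tber}(i) and Lemma~\ref{Lslow}, $\mu_1(x_n-s_2)\le n/2$ for large $n$. On the other hand $x_n$ is infected at time $n$, so $n\le T(x_n)$. For large $n$, this forces $x_n\notin C_p^\infty$. Hence the wake has an infinite component.

\step{Step 2.} Conversely, suppose that the wake has an infinite component. The product measure is mixing. So, if the sources are far enough apart, then with positive probability $s_1\in C_p^\infty$ and $s_2$ lies in an infinite component $W$ of the wake. Let $D_W$ be the graph distance in $W$. By Lemma~\ref{Lslow}, all but finitely many edges $\{y,y'\}$ with $y\in W$ and $y'\in C_p^\infty$ satisfy
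$$T(y')\le D_W(s_2,y).$$
The exceptional edges are not $p$-open. Making them $q$-closed changes neither $T$ nor $W$. By finite energy, with positive probability the inequality thus holds for every $q$-open edge that leaves $W$.

On this event, induction on time shows that yellow reaches each $y'\in C_p^\infty$ at time $T(y')$, and that blue reaches each $y\in W$ at time $D_W(s_2,y)$ and never leaves $W$. Both survive, which proves (ii).

\step{Step 3.} With $b$ as in (ii), choose $a'\in(a,2)$ and $b'<b$ such that $b'\zeta(a')>1$. Then $b'>a'$. Also $\pcf\ge1/d$. For large $d$, both (i) and (ii) therefore apply to all pairs with $a<2dp<a'$ and $b'<2dq<b$. By monotonicity, the same sources can be used in Step~2 for all these pairs. \qed

\begin{thebibliography}{99}

\bibitem{ADH} D.~Ahlberg, M.~Deijfen and C.~Hoffman.
The two-type Richardson model in the half-plane.
\emph{Ann. Appl. Probab.}, 30:2261--2273, 2020.

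\bibitem{Ale} K.~S. Alexander.
Approximation of subadditive functions and convergence rates in limiting-shape results.
\emph{Ann. Probab.}, 25:30--55, 1997.

\bibitem{AEK} G.~Amir, D.~Elboim and G.~Kozma.
No coexistence in the two-type Richardson model when one side is stronger than the other.
arXiv:2611.30382, 2026.

\bibitem{AP} P.~Antal and A.~Pisztora.
On the chemical distance for supercritical Bernoulli percolation.
\emph{Ann. Probab.}, 24:1036--1048, 1996.

\bibitem{BDNS} B.~Bock, M.~Damron, C.~M. Newman and V.~Sidoravicius.
Percolation of finite clusters and shielded paths.
arXiv:1811.01678, 2018.

\bibitem{CD} J.~T. Cox and R.~Durrett.
Oriented percolation in dimensions $d\ge4$: bounds and asymptotic formulas.
\emph{Math. Proc. Cambridge Philos. Soc.}, 93:151--162, 1983.

\bibitem{DCT} H.~Duminil-Copin and V.~Tassion.
A new proof of the sharpness of the phase transition for Bernoulli percolation on $\Zd$.
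\emph{Enseign. Math.}, 62:199--206, 2016.

\bibitem{GM05} O.~Garet and R.~Marchand.
Coexistence in two-type first-passage percolation models.
\emph{Ann. Appl. Probab.}, 15:298--330, 2005.

\bibitem{GM06} O.~Garet and R.~Marchand.
Competition between growths governed by Bernoulli percolation.
arXiv:math/0507133, 2005.

\bibitem{GM08} O.~Garet and R.~Marchand.
First-passage competition with different speeds: positive density for both species is impossible.
arXiv:math/0608667, 2006.

\bibitem{GM10} O.~Garet and R.~Marchand.
D\'eviations mod\'er\'ees de la distance chimique.
arXiv:0907.0697, 2009.

\bibitem{GHK} G.~R. Grimmett, A.~E. Holroyd and G.~Kozma.
Percolation of finite clusters and infinite surfaces.
arXiv:1303.1657, 2013.

\bibitem{HP98} O.~H\"aggstr\"om and R.~Pemantle.
First passage percolation and a model for competing spatial growth.
\emph{J. Appl. Probab.}, 35:683--692, 1998.

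\bibitem{HP00} O.~H\"aggstr\"om and R.~Pemantle.
Absence of mutual unbounded growth for almost all parameter values in the two-type Richardson model.
\emph{Stochastic Process. Appl.}, 90:207--222, 2000.

\bibitem{Hof} C.~Hoffman.
Coexistence for Richardson type competing spatial growth models.
\emph{Ann. Appl. Probab.}, 15:739--747, 2005.

\bibitem{Jac} A.~Jacquet.
Geodesics cross any pattern in first-passage percolation without any moment assumption and with possibly infinite passage times.
arXiv:2310.04091, 2023.

\bibitem{JRS} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen.
Differentiability of the shape function in the planar corner growth model.
arXiv:2611.33433, 2026.

\bibitem{Kes63} H.~Kesten.
On the number of self-avoiding walks.
\emph{J. Math. Phys.}, 4:960--969, 1963.

\bibitem{Kes90} H.~Kesten.
Asymptotics in high dimensions for percolation.
In \emph{Disorder in Physical Systems}, pages 219--240. Oxford Univ. Press, 1990.

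\bibitem{Kes93} H.~Kesten.
On the speed of convergence in first-passage percolation.
\emph{Ann. Appl. Probab.}, 3:296--338, 1993.

\bibitem{LSS} T.~M. Liggett, R.~H. Schonmann and A.~M. Stacey.
Domination by product measures.
\emph{Ann. Probab.}, 25:71--95, 1997.

\bibitem{Mar} J.~B. Martin.
Linear growth for greedy lattice animals.
\emph{Stochastic Process. Appl.}, 98:43--66, 2002.

\bibitem{CN} C.~M. Newman.
A surface view of first-passage percolation.
In \emph{Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)}, pages 1017--1023. Birkh\"auser, 1995.

\bibitem{MN} M.~E.~J. Newman.
Threshold effects for two pathogens spreading on a network.
\emph{Phys. Rev. Lett.}, 95:108701, 2005.

\bibitem{OAI} OpenAI.
Strict convexity and differentiability of the planar exponential first-passage limit shape.
Preprint, \texttt{github.com/openai/math}, 2026.

\end{thebibliography}

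\end{document}
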